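\documentclass{amsart}
\usepackage{fullpage,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Q}{\mathcal Q}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Cascade of Caustics of the $N$-Soliton for $N$ Large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We analyze the solution of the focusing nonlinear Schr\"odinger equation with initial condition $N\,\mathrm{sech}(x)$, as $N\to\infty$, near the axis $x=0$ and for arbitrarily large semiclassical times. Lyng and Miller explained the secondary caustic with the help of numerics, and conjectured that there are infinitely many caustics, the genus rising by two at each. We prove that this cascade occurs on the axis. There are times $1/2=t_1<t_2<\cdots$ with $t_k=\pi k/2+O(1)$ such that the genus is exactly $2k$ between $t_k$ and $t_{k+1}$, and every $t_k$ is a gradient catastrophe. The theta-function formula of genus $2k$ holds with error $O(N^{-1})$ in an open neighborhood of this interval of the axis, finitely many instants excepted. The proof encodes the $g$-function in an entire function with only real zeros and uses no numerical input.
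\end{abstract}
\maketitle

\section{Introduction}

For integer $N$, the initial condition $N\,\mathrm{sech}(x)$ generates a bound state of $N$ solitons of the focusing nonlinear Schr\"odinger equation \cite{SY}. After rescaling, this $N$-soliton is the solution $\psi_N$ of
\begin{equation}
i\hbar\psi_t+\tfrac12\hbar^2\psi_{xx}+|\psi|^2\psi=0,\qquad \psi(x,0)=\mathrm{sech}(x),\qquad \hbar=1/N .
\end{equation}
For large $N$ the $(x,t)$-plane splits into regions with different oscillatory behavior \cite{MK}. In each region one expects a modulated wavetrain attached to a hyperelliptic curve. The boundaries across which the genus of the curve changes are the \emph{caustics}.

Kamvissis, McLaughlin and Miller \cite{KMM} established genus zero before the primary caustic, which begins at $(x,t)=(0,1/2)$, and genus two just after it. Lyng and Miller \cite{LM} reduced the error to $O(N^{-1})$ and found a mechanism for the secondary caustic. A band of the $g$-function crosses the eigenvalues, this forces a further interpolant of the residues, and an inequality belonging to that interpolant eventually fails. The crossing and the failure were observed numerically, and the genus-four analysis in \cite{LM} is conditional on them. Lyng and Miller conjectured that the process repeats indefinitely, with genus $2k$ after the $k$th caustic.

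Later work bears on this conjecture without deciding it. The max-min approach of Kamvissis and Rakhmanov \cite{KR,K} aims at a finite-genus description for all times, but does not determine the genus. The first gradient catastrophe is understood in detail \cite{DGK,BT}. For related data without solitons there is only one caustic \cite{TVZ}, while a sequence of breaking curves has been predicted for a rectangular pulse \cite{EKT}. The simulations of Biondini and Oregero \cite{BO} show repeated catastrophes and a third caustic, and they list the behavior beyond the second as open. We know of no published proof that even the secondary caustic exists.

Here we prove the conjectured cascade on the axis $x=0$, and find the time of the $k$th transition up to a bounded error. The result is stated in \S\ref{sec:result}. In \S\ref{sec:curve} we describe the spectral curve by an entire function $G$. We show that if the zeros of $G$ are real, then the bands have the required topology and obey bounds uniform in time. In \S\ref{sec:higher} we continue $G$ to all $t>0$, and show that the genus goes up at every degeneration. In \S\ref{sec:rh} we deduce the asymptotics of $\psi_N$.

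Several of our tools are borrowed. The function $G$ is an analogue of the Marchenko--Ostrovskii discriminant \cite{MO}. Uniqueness of differentials with real periods is the usual nondegeneracy argument of Whitham theory \cite{GK}. Lemma~\ref{lem:sign} adapts the convex hull property of sets of minimal capacity \cite{St}. The interpolation and steepest descent steps are those of \cite{DZ,KMM,BKMM,LM}.

An asterisk denotes entrywise complex conjugation, and $\sigma_2,\sigma_3$ are Pauli matrices.

\section{The Inverse Problem and the Main Result}\label{sec:result}

\subsection{Discrete Riemann-Hilbert problem.}
Put $\lambda_{N,n}=i-i(n+\frac12)\hbar$ for $0\le n<N$, and
\[
P(\lambda)=\prod_n\frac{\lambda-\lambda_{N,n}^*}{\lambda-\lambda_{N,n}},\qquad
c_n=(-1)^{n+1}\mathop{\mathrm{Res}}_{\lambda_{N,n}}P(\lambda)e^{2i(\lambda x+\lambda^2t)/\hbar}.
\]
Let $\mathbf m(\lambda)=\sigma_2\mathbf m(\lambda^*)^*\sigma_2$ be the rational matrix that tends to $\mathbb I$ at infinity and whose poles in the upper half-plane are simple poles at the $\lambda_{N,n}$, with
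\[
\mathop{\mathrm{Res}}_{\lambda_{N,n}}\mathbf m=\lim_{\lambda\to\lambda_{N,n}}\mathbf m\begin{bmatrix}0&0\\c_n&0\end{bmatrix}.
\]
Then $\psi_N=2i\lim_{\lambda\to\infty}\lambda m_{12}$ \cite[\S3.1]{LM}. (We cite \cite{LM} by the numbering of the arXiv version.)

\subsection{Wavetrains and the cascade.}
Take disjoint arcs $I_0,\dots,I_k$ in the upper half-plane, called \emph{bands}, with $I_0$ starting at the origin. Call their other $2k+1$ endpoints $\lambda_j$, and link the bands in a chain by further arcs. The \emph{outer model problem} asks for a matrix $\dot{\mathbf P}$ with the symmetry and normalization of $\mathbf m$, at most inverse fourth-root singularities at the endpoints, and jumps
\[
\begin{bmatrix}0&ie^{-i\kappa}\\ie^{i\kappa}&0\end{bmatrix}\ \text{on a band},\qquad e^{i\kappa\sigma_3}\ \text{on a link},
\]
where $\kappa$ is a real constant on each arc. It is solved by theta functions of the curve with branch points $\lambda_j,\lambda_j^*$, which has genus $2k$. Away from the endpoints, the solution is bounded uniformly in the constants (\cite[Chapter 4]{KMM}, \cite[\S3.6]{LM}). We call $2i\lim\lambda\dot P_{12}$ a \emph{wavetrain of genus $2k$}.

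\begin{theorem}\label{thm}
There are a constant $C$, times $\frac12=t_1<t_2<\cdots$, and finite sets $E_k\subset(t_k,t_{k+1})$ such that the following hold for every $k\ge1$.
\begin{enumerate}
\item[(i)] $|t_k-\pi k/2|\le C$.
\item[(ii)] There is an open set $\mathcal U_k$ in the $(x,t)$-plane containing $\{0\}\times((t_k,t_{k+1})\setminus E_k)$ such that
\[
\psi_N(x,t)=\Psi_N(x,t)+O(N^{-1})
\]
uniformly on compact subsets of $\mathcal U_k$. Here $\Psi_N$ is the wavetrain of genus $2k$ constructed in \S\ref{sec:rh}. Its endpoints $\lambda_j(x,t)$ are distinct, real analytic, and independent of $N$.
\item[(iii)] For $x=0$ the endpoints are a point $ib(t)$, $b\ge1$, and $k$ pairs symmetric about the imaginary axis. They remain distinct and analytic throughout $(t_k,t_{k+1})$. The set $E_k$ consists of the times when $b=1$.
\item[(iv)] Each $t_k$ is a gradient catastrophe: $b(t_k)-b(t)$ is asymptotic to a positive multiple of $\sqrt{t_k-t}$ as $t\uparrow t_k$. As $t$ passes $t_k$, one new pair of endpoints emerges from $ib(t_k)$.
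\end{enumerate}
\end{theorem}

Thus every even genus occurs, in increasing order, and the genus on the axis is $4t/\pi+O(1)$.

\section{The Spectral Curve on the Axis}\label{sec:curve}

In this section and the next, $x=0$. We represent $\lambda=\xi+i\eta$ by $z=\eta+i\xi$, so that the eigenvalues lie on the real interval $(0,1)$. We write $\omega=z^2$, and $\Q$ for the open first quadrant. The derivative of the exponent in the steepest descent method is defined only up to sign and up to multiples of $2\pi$, so we work with a trigonometric function of it.

\subsection{Admissible discriminants.}
Let $t>0$, and let $G$ be an even entire function that is real on the real axis. Put
\[
D=\frac{G^2}{z^2-1},\qquad \Delta=G^2+1-z^2=(z^2-1)(D-1).
\]
We impose the following conditions, and a fourth one below.
\begin{enumerate}
\item[(a)] For large $|z|$, $G=-\sqrt{z^2-1}\,\sin\theta$, where $\theta-2tz$ is odd, holomorphic at infinity, and $O(z^{-3})$.
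\item[(b)] The zeros of $G$ are real and simple. Of the positive ones, $z_1<z_2<\cdots$, exactly $m\ge1$ lie in $(0,1)$.
\item[(c)] For some $b\ge1$, $\Delta\ge0$ on $[0,b]$ and $\Delta\le0$ on $[b,\infty)$. Also, $\Delta$ vanishes strictly between any two zeros of $G$ in $[b,\infty)$.
\end{enumerate}
Note that $D=\sin^2\theta$, and that $b=1$ exactly when $G(1)=0$. In the upper half-plane let $\alpha=-\Im\log(-D)$, normalized to vanish on the imaginary axis. By Hadamard factorization, $\alpha$ is the principal-value Poisson integral of its boundary values. These are odd in $\eta$, and for $\eta>0$ they equal
\[
2\pi\,\#\{l:z_l<\eta\}-\pi\mathbf 1_{\{\eta>1\}}.
\]

\begin{lemma}\label{lem:level}
The subset of $(1,z_{m+1})$ where $D'\ge0$ is empty or a compact interval $[z_*,z_{**}]$. The derivative $D'$ has no zeros in $(1,z_{m+1})$ other than $z_*$ and $z_{**}$, and at most two counted with multiplicity.

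For $l\le m$ there is a curve $L_l$ from $z_l$ to infinity on which $\alpha=(2l-1)\pi$, the distance $|z-z_l|$ increases, and $D$ increases from $0$ to $\infty$. It lies in $\Q$, except that $L_m$ contains $[z_*,z_{**}]$. Moreover,
\begin{equation}\label{eq:order}
\text{if $z''$ precedes $z'$ on $L_l$ and $\xi''\ge\xi'$, then $\eta''<\eta'$.}
\end{equation}
At all other points of $\Q$ where $D>0$ we have $D>1$. The zeros of $\Delta$ beyond $z_{m+1}$ are double.
\end{lemma}

\begin{proof}
On $(1,z_{m+1})$ the function $(\omega-1)D_\omega/D=2\sum_l(\omega-1)/(\omega-z_l^2)-1$ is strictly concave in $\omega$ and negative near both ends. This proves the first paragraph.

Suppose that $(\alpha(s)-c)(s-s_0)\ge0$ for real $s$. On the semicircle $z=s_0+\rho e^{i\gamma}$,
\begin{equation}\label{eq:radial}
\frac{\partial}{\partial\cos\gamma}\,\frac{\alpha(z)-c}{\xi}=\frac{2\rho}{\pi}\int\frac{(\alpha(s)-c)(s-s_0)}{|z-s|^4}\,ds>0 .
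\end{equation}
Take $c=(2l-1)\pi$ and $s_0=z_l$, with $l\le m$. Each semicircle then contains exactly one point where $\alpha=c$, and this point is not critical. The only possible exception is when $l=m$ and the right end of the semicircle lies in $(1,z_{m+1})$. There the quotient in \eqref{eq:radial} tends to $-D'/D$, so the point exists if and only if $D'<0$ at that end. This gives $L_l$. The function $D$ is monotone along it, and tends to infinity by (a).

For $l>m$, take for $s_0$ a zero of $\Delta$ in $(z_l,z_{l+1})$. By \eqref{eq:radial}, just one curve with $\alpha=c$ rises from $s_0$, so the zero is double. On this curve $D>1$, so it cannot return to the real axis. It therefore meets every semicircle about $s_0$ and exhausts the level set.

It remains to prove \eqref{eq:order}. Where $\eta\le z_l$ we have $|z\mp z_l|\le|z\mp1|$, so
\[
-\Im\frac{D'}{D}=\xi\sum_\pm\Big(\sum_j\frac{2}{|z\mp z_j|^2}-\frac1{|z\mp1|^2}\Big)>0,
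\]
and $\xi$ increases along $L_l$. Since $|z-z_l|$ increases too, a point of $L_l$ with $\eta\le z_l$ is higher than all earlier points. Hence $\eta'>z_l$ in \eqref{eq:order}. As $|\eta'-z_l|>|\eta''-z_l|$, the claim follows.
\end{proof}

Let $\zeta_l$ be the point of $L_l$ where $D=1$, and let $C_l$ be the part of $L_l$ from $z_l$ to $\zeta_l$. Let $W$ be the component of $\Q\setminus\bigcup C_l$ adjacent to the imaginary axis. It is simply connected, and $D\notin[0,1]$ in it. So $\theta$ continues from infinity to $W$, with $\Im\theta>0$.

The function $\sin^2\theta$ maps each half-strip $|\Re\theta-l\pi|<\pi/2$, $\Im\theta>0$, onto $\mathbb C\setminus[0,\infty)$. Hence $\Re\theta-(l-\frac12)\pi$ has the sign of $\alpha-(2l-1)\pi$, and is negative to the left of $L_l$. Along the left side of $C_l$, $\theta$ increases from $(l-1)\pi$ to $(l-\frac12)\pi$. In $W$ set
\[
F=2\Im\int_0^z\theta\,dz,\qquad H=\Im\int_0^z z\,d\theta=\Im(z\theta)-\tfrac12F .
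\]
Both functions vanish on the imaginary axis, and by (a) also on the real axis near infinity. The last condition is
\begin{enumerate}
\item[(d)] $H(\zeta_l)=0$, or equivalently $F(\zeta_l)=(2l-1)\pi\Im\zeta_l$, for $1\le l\le m$.
\end{enumerate}
We call $G$ \emph{admissible at time $t$} if (a)--(d) hold.

\begin{lemma}\label{lem:types}
An admissible $G$ is of one of three kinds.
\begin{itemize}
\item \emph{Type I}: $b<z_*<z_{**}=\zeta_m$.
\item \emph{Type II}: $D$ has no critical point in $(1,z_{m+1})$, and $\zeta_m\in\Q$.
\item \emph{Catastrophe}: $b=z_*=z_{**}=\zeta_m$ is a triple zero of $\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
If $[z_*,z_{**}]$ is empty, we have type II. Otherwise $F=H=0$ on the real axis to the right of both $b$ and $z_{**}$, because $\theta$ is real there.

Suppose that $z_*<b$. Then $z_{**}<b$ by (c), and integrating $\partial_\eta F=2\Im\theta$ from $b$ gives $F(z_*)<0$. On the other hand, $\zeta_m$ equals or precedes $z_*$ on $L_m$. Between them $\theta=(m-\frac12)\pi+iy$, with $y$ increasing from $0$. By (d),
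\[
F(z_*)=2\int y\,d\eta=2\int(z_*-\eta)\,dy\ge0,
\]
since $|z-z_m|$ increases along $L_m$. This is a contradiction, so $z_*\ge b$.

If $D(z_{**})<1$, then $\zeta_m$ lies beyond $z_{**}$, and $H(\zeta_m)=\pm\int_{z_{**}}^{\zeta_m}\xi\,d\theta\ne0$. Hence $D(z_{**})=1$, which leaves type I and the catastrophe.
\end{proof}

Let $k$ be the number of nonreal $\zeta_l$. Thus $k=m$ in type II, and $k=m-1$ otherwise. The points $\zeta_1,\dots,\zeta_k$ are simple zeros of $\Delta$, and its only zeros in $\Q$. The only positive zero of odd order is $b$. \emph{The curve $y^2=\Delta(z)$ therefore has $4k+2$ branch points and geometric genus $2k$.} Since $H$ vanishes at the branch points and $z\,d\theta$ has imaginary residues, $H$ is single-valued up to sign.

When $\zeta_m$ is real, we continue $\theta$ and $F$ across $C_m$ into the region that it encloses. In all cases, (d) gives
\begin{equation}\label{eq:left}
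F-2(l-1)\pi\xi=2\xi\big(\theta-(l-1)\pi\big)+2\int_z^{\zeta_l}\xi\,d\theta>0\qquad\text{on the left side of }C_l\cap\Q .
\end{equation}
For $l\le k$, the function $h_l:=F-(2l-1)\pi\xi$ changes sign across $C_l$. Therefore
\begin{equation}\label{eq:right}
F-2l\pi\xi<0\qquad\text{on the right side of }C_l .
\end{equation}
Put $A_l=2\int_{C_l}\xi\,|d\theta|>0$. Then $F(z_l-0)=A_l$, while $F(z_l+0)=-A_l$ for $l\le k$. Since also $F(0)=F(b)=0$,
\begin{equation}\label{eq:gaps}
2\int_0^{z_1}|\Im\theta|\,d\eta=A_1,\qquad
2\int_{z_l}^{z_{l+1}}|\Im\theta|\,d\eta=A_l+A_{l+1}\ \ (l<m),\qquad
2\int_{z_m}^{b}|\Im\theta|\,d\eta=A_m .
\end{equation}
For $1\le j<m$, $F$ has exactly one zero $\eta_j$ in $(z_j,z_{j+1})$. We set $\eta_0=0$ and $\eta_m=b$.

\subsection{Topology of the level curves.}
Call $G$ \emph{generic} if it is admissible, of type I or II, and has $b>1$. We assume this for the rest of the section.

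\begin{lemma}\label{lem:gamma}
For $1\le j<m$, the curve $\Gamma_j$ from $\eta_j$ on which $F=2j\pi\xi$ is a graph over $0<\xi<\infty$ and lies in $W$.
\end{lemma}

\begin{proof}
Since $\partial_\eta F>0$ in $W$, the curve continues as a graph over $\xi$ for as long as it stays in $W$. It cannot reach the imaginary axis, where $F=0$. By (a), it cannot escape to $\eta=\infty$ at finite height.

Suppose that it ends at a point $z''\in C_l$. By (d), $z''\ne\zeta_l$. By \eqref{eq:left} and \eqref{eq:right}, it cannot arrive from the left if $l>j$, or from the right if $l\le j$. So it has crossed $L_l$ beyond $\zeta_l$.

If $l\le j$, let $z'$ be the last crossing. After $z'$ the curve lies to the left of $L_l$, where $\partial_\xi(F-2j\pi\xi)=2(\Re\theta-j\pi)<0$. So both $\xi$ and $\eta$ increase from $z'$ to $z''$, contrary to \eqref{eq:order}.

If $l>j$, let $z'$ be the first crossing. Then $\xi''>\xi'$, so $L_l$ reaches the height $\xi'$ before it reaches $z'$. By \eqref{eq:order}, it first does so to the left of $z'$. That initial piece of $L_l$ separates $\eta_j$ from $z'$ in the strip $0<\xi<\xi'$. Thus $z'$ was not the first crossing.
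\end{proof}

The curves $\Gamma_j$ are disjoint. They cut $\Q$ into regions $S_1,\dots,S_m$, numbered from the left, with $C_l\cap\Q\subset S_l$.

\begin{lemma}\label{lem:cells}
If $l\le k$, the zero set of $h_l$ in $S_l$ consists of three arcs, joining $\zeta_l$ to $\eta_{l-1}$, to $\eta_l$ and to infinity. In type I, the zero set of $h_m$ in $S_m$ consists of an arc from $\eta_{m-1}$ to $b$ and an arc from $z_{**}$ to infinity.
\end{lemma}

\begin{proof}
In $S_l$ the function $h_l$ is harmonic and single-valued up to sign. Its zero set is smooth, except that three arcs meet at $\zeta_l$ when $l\le k$. It does not vanish on the lateral boundaries of $S_l$, or on $(\eta_{l-1},\eta_l)$. Along $(b,\infty)$ we have $h_m=2\xi(\theta-(m-\frac12)\pi)+O(\xi^3)$.

Zero arcs can therefore leave $S_l$ only at $\eta_{l-1}$, at $\eta_l$, at infinity and, for $S_m$ in type I, at $z_{**}$. Exactly one arc leaves at each of these exits. Indeed, $\partial_\eta F\neq0$ at $\eta_j$ for $j<m$; near $b$, $h_m$ behaves like $\Im(z-b)^{3/2}$; the point $z_{**}$ is a simple saddle; and near infinity (a) applies.

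By the maximum principle, $h_l$ cannot vanish on the whole boundary of a bounded region. This excludes loops, and also an arc from $b$ to $z_{**}$. Only the stated configurations remain.
\end{proof}

Let the \emph{cell} $\Omega_l$ be the bounded region between $(\eta_{l-1},\eta_l)$ and these arcs. We define two continuous functions $a$ and $Y$ on $\overline\Q$. In $\Omega_l$ set
\[
a=|h_l|,\qquad Y=(2l-1)\pi\xi .
\]
Outside the cells set $a=0$, and let $Y$ be the harmonic continuation of $F$ from the imaginary axis, taken without entering the cells.

Just outside $\Omega_l$, the difference $Y-(2l-1)\pi\xi$ is negative along the boundary arc from $\eta_{l-1}$. For $l\le k$ it is positive along the arc from $\eta_l$. On the real axis, $\partial_\xi a=-\pi$ on $(0,1)$ and $\partial_\xi a=0$ on $(1,\infty)$. Also
\[
\nu:=\partial_\xi Y=(2l-1)\pi\ \text{ on }(\eta_{l-1},\eta_l),\qquad \nu=2\theta\ \text{ on }(b,\infty).
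\]

\subsection{Bounds uniform in time.}

\begin{proposition}\label{prop:bounds}
There is an absolute constant $C$ such that every generic $G$ satisfies
\[
|m-2t/\pi|\le C,\qquad |z_l-l\pi/(2t)|\le C/t\quad(l\ge1).
\]
\end{proposition}

\begin{proof}
Put $r=Y-4t\xi\eta$ and $u_\pm=a\pm r$. Near a boundary arc of $\Omega_l$, let $h$ be the branch of $h_l$ that is positive in the cell. Up to a harmonic function, each of $u_\pm$ equals $h$ or $|h|$. So $u_\pm$ are subharmonic in $\Q$. They vanish on the imaginary axis and at infinity, and they equal $a$ on the real axis.

It follows that $M=\max(a+|r|)$ is attained at a maximum of $a$ on the real axis, that is, at some $z_l$ with $l\le m$. At that point $\partial_\xi u_\pm\le0$, which means $|4tz_l-(2l-1)\pi|\le\pi$.

Let $X=t\eta-(2l-1)\pi/4$, $\Xi=t\xi$ and $\mu=tM$. In $\Omega_l$, the inequality $|r|\le M$ reads $|X\Xi|\le\mu/4$. Hence on $\Omega_l$ and its reflection in the real axis,
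\[
w:=\Re(X+i\Xi)^4+\tfrac38\mu^2\ge X^4+\Xi^4 .
\]
The function $w$ is positive and harmonic, so $w^{1/4}$ is superharmonic. The even extension of $ta+\pi\Xi$ is subharmonic in the doubled cell, and equals $\pi|\Xi|\le\pi w^{1/4}$ on its boundary. Comparing the two at $z_l$, where $|X|\le\pi/4$, gives
\[
\mu^4\le\pi^4\big((\pi/4)^4+\tfrac38\mu^2\big).
\]
Therefore $\mu<2\pi$, that is, $|u_\pm|<2\pi/t$ everywhere.

Now fix a smooth even $\chi\ge0$, supported in $[-1,1]$, with $\chi(0)=1$. For $X_0\ge1$, apply Green's formula to $u_\pm$ and the test function $\chi(t\eta-X_0)\chi(t\xi)$. Subharmonicity gives
\[
\int\chi(t\eta-X_0)\,\partial_\xi u_\pm\big|_{\xi=0}\,d\eta\le CM\le C'/t .
\]
Since $\partial_\xi u_\pm=\partial_\xi a\pm(\nu-4t\eta)$, the weighted averages of $\nu-4t\eta$ over windows of length $2/t$ are bounded by an absolute constant.

We have $\nu>0$, and $\nu(\eta')\ge\nu(\eta)-2\pi$ for $\eta'>\eta$. Using the windows on either side of a point, we find that $\nu-4t\eta$ is bounded pointwise. Finally, $\nu(1)=(2m-1)\pi$, and $\nu(z_l)$ is $(2l-1)\pi$ or $(2l-2)\pi$.
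\end{proof}

\section{Transition to Higher Genus}\label{sec:higher}

We say that admissible functions converge if their times converge and their functions $\theta-2tz$ converge uniformly on a fixed neighborhood of infinity. The functions $G$ then converge locally uniformly.

Under a small admissible perturbation, a double zero of $\Delta$ stays double. It cannot split along the real axis, by (c). If it split into a nonreal pair, the new zero would be $\zeta_m$, with a real critical point of $D$ in $(1,z_{m+1})$ nearby. Lemma~\ref{lem:types} forbids this.

\subsection{Continuation between catastrophes.}

\begin{lemma}\label{lem:ift}
Near an admissible $G$ of type I or II, the admissible functions form a single real-analytic branch parametrized by $t$. The number $k$ is constant on this branch.
\end{lemma}

\begin{proof}
Write $-\Delta=\Sigma E^2$. Here $E$ is entire in $\omega$, and $\Sigma(\omega)$ is the monic polynomial with roots $b^2$ and $\zeta_l^2,\zeta_l^{*2}$, $l\le k$. Differentiating $\sin^2\theta=D$ gives
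\begin{equation}\label{eq:dtheta}
d\theta=\frac{B(\omega)\,d\omega}{(\omega-1)\sqrt{\Sigma(\omega)}},\qquad B=\pm\frac{(\omega-1)G_\omega-G/2}{E}.
\end{equation}
The function $B$ is entire. By (a), it is a real polynomial of degree $k+1$ with leading coefficient $t$. At a root $\omega\ne1$ of $\Sigma$ its numerator equals $G\Delta_\omega/2$, which is not zero. The $3k+2$ free coefficients of $B$ and $\Sigma$ satisfy the $3k+2$ real equations
\begin{equation}\label{eq:system}
4B(1)^2+\Sigma(1)=0,\qquad \theta=2tz+O(z^{-3}),\qquad \theta(\zeta_l)=(l-\tfrac12)\pi,\qquad H(\zeta_l)=0\quad(l\le k).
\end{equation}
Here $\theta$ is the primitive of \eqref{eq:dtheta} that is odd at infinity. The paths of integration avoid $\omega=1$ and $\omega=b^2$, so the equations are analytic even when $b=1$.

Conversely, take a nearby solution of \eqref{eq:system}. The first equation makes the residue of $d\theta$ at $\omega=1$ equal to $\pm i/2$, unless $b=1$, in which case $\theta$ is bounded there. So $G=-\sqrt{\omega-1}\sin\theta$ is unchanged by loops about $1$, about infinity and about the nonreal roots of $\Sigma$. It is then also unchanged about $b^2$. Its finite singularities are removable, so it is entire.

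Condition (b) persists by Rouch\'e's theorem and (a). Condition (c) persists because $\theta$ remains real and analytic on $(b,\infty)$. Condition (d) is imposed at the nonreal $\zeta_l$, and is automatic at $z_{**}$.

It remains to show that the Jacobian at fixed $t$ is injective. Let $\delta\theta$ be the variation, at fixed $z$, produced by a vector in its kernel. It changes sign about the roots of $\Sigma$, has at most inverse square-root singularities there, and is $O(z^{-3})$ at infinity. The last equations in \eqref{eq:system} say that $\Im\int_0^z\delta\theta\,dz$ vanishes at the $\zeta_l$. It vanishes on both axes near infinity, and hence at $b$. Its modulus is therefore a bounded subharmonic function in the plane, and $\delta\theta=0$.

By \eqref{eq:dtheta}, $2\Sigma\,\delta B=B\,\delta\Sigma$. So $\delta\Sigma$ vanishes at every root of $\Sigma$; when $b=1$, use the first equation in \eqref{eq:system} for that root. Thus $\delta\Sigma=\delta B=0$.
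\end{proof}

\subsection{Passage through a catastrophe.}
Let $G$ be a catastrophe at time $t_*$. Then $b>1$, because a zero of $\Delta$ at $1$ is simple. We now include all three zeros near $b^2$ in $\Sigma$, through a real factor
\[
K(s)=s^3+ps+q,\qquad s=\omega-\beta .
\]
The degree of $B$ becomes $k+2$. Near $s=0$ write $d\theta=U(s)\,ds/\sqrt K$, and decompose
\[
U=Kv'+\tfrac12K'v+u_0+u_1s,
\]
with $v$ analytic and $u_0,u_1$ constant. For $K=s^3$, the map $(v,u_0,u_1)\mapsto U$ is an isomorphism for the power series norms $\sum(n+1)|v_n|\rho^n$ and $\sum|U_n|\rho^n$. So the decomposition exists for nearby $K$, and depends analytically on the parameters.

We add the equations $u_0=u_1=0$ to \eqref{eq:system}. Together with the monodromy argument above, they say that
\[
\theta=(m-\tfrac12)\pi+v\sqrt K,\qquad v(0)>0 .
\]
Every nearby solution gives an entire $G$ satisfying (a) and (b), and every nearby admissible function arises in this way. Counting $t$, there are $3k+6$ unknowns and $3k+4$ equations.

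At the catastrophe,
\begin{equation}\label{eq:var}
\delta\theta=\frac{v\,(\delta q+s\,\delta p-3s^2\delta\beta)}{2s^{3/2}}+s^{3/2}\delta v .
\end{equation}
If $\delta q=\delta t=0$, the argument of Lemma~\ref{lem:ift} gives $\delta\theta=0$, and then all the variations vanish. Thus the solutions form an analytic surface with coordinates $(q,t)$. The direction of the transition is decided by the next lemma.

\begin{lemma}\label{lem:sign}
At the catastrophe, $\partial p/\partial t>0$.
\end{lemma}

\begin{proof}
We first show that the points $\zeta_l^2$, $l<m$, lie outside the closed disk with diameter $[1,b^2]$. Put $w=(\omega-b^2)/(b^2-1)$, and let $w_l$ correspond to $z_l^2$. Then $D=(1+w)^{-1}\prod(1-w/w_l)^2$. Since $\log D$ has a triple zero at $w=0$,
\[
2\sum w_l^{-1}=-1,\qquad 2\sum w_l^{-2}=1 .
\]
In particular $|w_l|\ge\sqrt2$. For $|w|\le1$ it follows that
\[
\Big|2\sum\log(1-w/w_l)\Big|\le1+\frac{1}{2-\sqrt2}<\pi .
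\]
As $\arg(1+w)\ge0$, we obtain $\alpha>(2m-2)\pi$ in the upper half of $|w|\le1$. But $\alpha(\zeta_l)\le(2m-3)\pi$, which proves the claim.

Now take the variation with $\delta q=0$ and $\delta t=1$, and set
\[
\sigma=\int_0^z(z\,d\theta-t\,\delta\theta\,dz).
\]
This function is regular at infinity and has logarithmic singularities at $z=\pm1$. Its imaginary part vanishes at all the branch points, on the imaginary axis, and on $(b,\infty)$.

Regard $\mathcal G=|\Im\sigma|$ as a function of $y=1/(\omega-1)$. It is subharmonic in the plane, grows like $\frac12\log|y|$, and is harmonic off its compact zero set $Z$. Up to a constant, it is therefore the logarithmic potential of a positive measure on $Z$. The support of this measure contains $[-1,y_b]$, where $y_b=1/(b^2-1)$.

Let $y_0$ be a point of $Z$ with maximal real part. Every point of $Z$ is at least as close to $y_0-\varepsilon$ as to $y_0+\varepsilon$. Fatou's lemma gives
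\begin{equation}\label{eq:hull}
\mathcal G(y_0+\varepsilon)-\mathcal G(y_0-\varepsilon)\ge c\,\varepsilon
\end{equation}
for some $c>0$ and all small $\varepsilon>0$. If $y_0$ were not a branch point, $\mathcal G$ would locally be the modulus of a harmonic function, and the left side would be $O(\varepsilon^2)$.

The branch points are $-1$, $y_b$, and the images of $\zeta_l^2,\zeta_l^{*2}$. By the first step, the last of these satisfy $\Re y<y_b$. Hence $y_0=y_b$, and $\Im\sigma$ has no zero for $1<z<b$. Also, \eqref{eq:hull} excludes $\mathcal G=O(|y-y_b|^{3/2})$, so $\sigma$ has a nonzero square-root term at $b$.

Continue from $(b,\infty)$ to $(1,b)$ through $\Q$. There $\sqrt s=i|s|^{1/2}$ and $\Im\theta=\Im(vs^{3/2})<0$. Thus $\Im\theta$ and $\Im\sigma$ tend to $-\infty$ as $z\downarrow1$, and so $\Im\sigma<0$ on $(1,b)$. By \eqref{eq:var}, the square-root term of $\sigma$ is a negative multiple of $\delta p\,\sqrt s$. Therefore $\delta p>0$.
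\end{proof}

\begin{proposition}\label{prop:pass}
Near a catastrophe at $t_*$, every admissible function with $t<t_*$ is of type I and has the same $k$. For these functions, $b(t_*)-b$ is asymptotic to a positive multiple of $\sqrt{t_*-t}$. For $t$ slightly larger than $t_*$ there is an analytic branch of admissible functions of type II, with $k$ increased by one, that tends to the catastrophe as $t\downarrow t_*$.
\end{proposition}

\begin{proof}
Put $\varepsilon=\max(|p|^{1/2},|q|^{1/3})$. By Lemma~\ref{lem:sign},
\begin{equation}\label{eq:time}
t-t_*=c\,p+O(\varepsilon^3),\qquad c>0 .
\end{equation}
A catastrophe has $p=q=0$, and so $t=t_*$. In type I, $K=(s+2e)(s-e)^2$ with $e>0$. Then $p=-3e^2$ and $b^2=\beta-2e$, while $\beta$ changes by $O(e^2)$. This gives the square-root law.

Suppose now that $K$ has one real root $s_0$, and a root $s_1$ in the upper half-plane. Condition (d) for $l=m$ is
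\[
\Im\int_{s_0}^{s_1}\frac{v\sqrt K}{2z}\,ds=0 .
\]
After scaling by $\varepsilon$, the left side tends to a positive multiple of $J(p,q)=\Im\int_{s_0}^{s_1}\sqrt K\,ds$. Integrating along rays through $s=0$, with $I=\int_0^1\sqrt{1-s^3}\,ds$, we find
\begin{equation}\label{eq:J}
J(0,1)=\tfrac{\sqrt3}{2}I>0,\qquad J(0,-1)=-\tfrac32I<0 .
\end{equation}

Consider admissible functions of type II that tend to the catastrophe. A limit point of $p/\varepsilon^2$ cannot be negative, since $D=1-v^2K+\cdots$ would then have two real critical points near $b$. It cannot be zero, by \eqref{eq:J}. So it is positive, and $t>t_*$ by \eqref{eq:time}. This proves the assertions about $t<t_*$.

For small $t-t_*>0$, let $q$ range over $|q|\le\Lambda(t-t_*)^{3/2}$, with $\Lambda$ large and fixed. Then $p>0$, so $K$ has just one real root and (c) holds. By \eqref{eq:J}, the integral in (d) has opposite signs at the two ends of the range. Hence there is an admissible function of type II inside it.

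By Lemma~\ref{lem:ift}, each such function continues analytically in $t$, and it cannot leave through the ends of the range. This gives the branch.
\end{proof}

\subsection{Compactness.}

\begin{lemma}\label{lem:compact}
Let $G_n$ be generic, with a fixed $k\ge1$, at times tending to $T\in(0,\infty)$. Then a subsequence converges to an admissible function at time $T$.
\end{lemma}

\begin{proof}
We may assume that $m$ and the type are fixed. By Proposition~\ref{prop:bounds}, the products $G_n/G_n(i)=\prod(z_l^2-\omega)/(z_l^2+1)$ form a normal family, with nonzero limits. By (c), $\max D_n=1$ on a fixed long interval beyond $b$. So $G_n(i)$ is bounded away from $0$ and $\infty$. Along a subsequence, $G_n\to G\not\equiv0$ locally uniformly, and $G$ has only real zeros.

The product formula gives two limits as $\omega\to\infty$ in the upper half-plane, both uniform in $n$. In $\Re\omega\le0$ we have $|D_n|\to\infty$, and in $\Re\omega\ge0$ we have $\alpha_n\to\infty$. Hence the $\zeta_l$ stay bounded, and so does $b\le z_{m+1}$. The functions $\theta_n-2tz$ are then holomorphic outside a fixed disk. Their derivatives converge on a large circle, which gives (a).

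Next we prove (b). Two zeros cannot merge at a point greater than $1$, because $D_n=1$ somewhere between them. Suppose that $G$ has a multiple zero $z^0\in[0,1]$. If $z^0=1$, then $b\to1$, since $\Delta$ has a simple zero there. In every case, each $z_l\to z^0$ with $l\le m$ borders an interval in \eqref{eq:gaps} whose length tends to zero. So $A_l\to0$ for these $l$.

However, $D$ vanishes at $z^0$ to order at least three. So there is an arc from $z^0$ into $\Q$ on which $0<D<1$. By Lemma~\ref{lem:level}, this arc is a limit of pieces of some $C_l$. Following $C_l$ in the direction of decreasing $D_n$ shows that $z_l\to z^0$. For this $l$, the number $A_l$ is bounded below, which is a contradiction.

In type II we cannot have $z_m\to1$. For then $D$ would be nonnegative and nonincreasing just to the right of its zero at $1$. Hence the limit has at least $k\ge1$ zeros in $(0,1)$. Condition (c) passes to the limit as well: if $z_m\to1$ in type I, then $z_{**}$ supplies the required zero of $\Delta$. Finally, (d) passes to the limit because $\theta_n$ is locally bounded away from $z=1$.
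\end{proof}

\subsection{The cascade.}\label{sec:cascade}
For $0<t\le\frac12$, let $b^2\in(1,2]$ solve $b^2=1+t^2b^4$. Put $c=tb^2$ and $R=\sqrt{z^2-b^2}$, and set
\[
G=-R\sin(2tR)-c\cos(2tR),\qquad \theta=2tR+\arctan(c/R).
\]
This corresponds to the genus-zero solution of \cite{KMM}. Condition (a) is immediate, and
\[
\Delta=-\big(R\cos(2tR)-c\sin(2tR)\big)^2 .
\]
We have $G(1)=-ce^{-2tc}<0$. Also $G(0)=b\big(\sinh(2tb)-tb\cosh(2tb)\big)>0$, because $tb\le1/\sqrt2$. So $G$ has a zero in $(0,1)$, and further zeros on $(b,\infty)$ where $\theta=\pi,2\pi,\dots$. Comparison with $z\sin(2tz)$ by Rouch\'e's theorem shows that these and their negatives are all the zeros, and that they are simple.

For $t<\frac12$, $\theta$ first decreases from $\theta(b)=\pi/2$ and then increases. So $G$ is admissible of type I, with $m=1$ and $k=0$. At $t_1=\frac12$ it is a catastrophe.

Suppose inductively that we have reached a catastrophe at $t_k$ with $k-1$ nonreal $\zeta_l$. Proposition~\ref{prop:pass} starts a branch with $k$ of them. Continue it by Lemma~\ref{lem:ift} over a maximal interval $(t_k,t_{k+1})$.

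The function $G(1)$ is analytic in $t$ and nonzero near $t_k$, so generic times are dense in this interval. Since $m\in\{k,k+1\}$, Proposition~\ref{prop:bounds} gives $|t-\pi k/2|\le C$ throughout it. In particular $t_{k+1}<\infty$.

By Lemma~\ref{lem:compact}, the branch has an admissible limit point at $t_{k+1}$. By maximality and Lemma~\ref{lem:ift}, this is a catastrophe. Proposition~\ref{prop:pass} shows that the branch converges to it, and that it has $k$ nonreal $\zeta_l$. This completes the induction. Since $G(1)\ne0$ near both ends of the interval, the set $E_k$ of its zeros is finite.

Take as endpoints $ib$ and $\pm\Im\zeta_l+i\Re\zeta_l$, $l\le k$. Parts (i), (iii) and (iv) of Theorem~\ref{thm} now follow. It remains to show that these endpoints govern $\psi_N$.

\section{Asymptotic Analysis}\label{sec:rh}

\subsection{Interpolants and the $g$-function.}
We return to the variable $\lambda=\xi+i\eta$. Put
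\[
\theta^0=\pi(1+i\lambda),\qquad L=\int_0^1\log\frac{\lambda+is}{\lambda-is}\,ds .
\]
For every integer $l$, the function
\[
f_l=i^{1-2l}P\exp\big\{[2i(\lambda x+\lambda^2t)-i(2l-1)\theta^0]/\hbar\big\}
\]
has residue $c_n$ at $\lambda_{N,n}$. The three interpolants of \cite{LM} are $f_0,f_1,f_2$.

Let $\overline L=L\mp i\theta^0$ for $\pm\xi>0$; this function is analytic across $(0,i)$. By Stirling's formula (see \cite[\S3.7]{LM}),
\[
P=Se^{L/\hbar},\qquad 2P\cos(\theta^0/\hbar)=Te^{\overline L/\hbar},\qquad S,T=1+O(\hbar).
\]
The estimates hold on compact subsets of the closed upper half-plane that avoid $[0,i]$ in the case of $S$, and $\{0\}\cup[i,i\infty)$ in the case of $T$. Given $g$, define
\[
\phi_l=2i(\lambda x+\lambda^2t)+L-i(2l-1)\theta^0-2g .
\]
Up to unimodular constants, $f_le^{-2g/\hbar}=Se^{\phi_l/\hbar}$ and $(f_l-f_{l+1})e^{-2g/\hbar}=Te^{\phi/\hbar}$. Here $\phi=\phi_{l+1}$ for $\xi>0$, and $\phi=\phi_l$ for $\xi<0$.

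Now fix $x=0$ and $t\in(t_k,t_{k+1})\setminus E_k$, so that $G$ is generic. Transfer $a$, $Y$ and the cells to the $\lambda$-plane, and extend them evenly in $\xi$. The doubled cells are stacked along $(0,ib)$ and touch at the points $i\eta_l$. For $l\le k$, the $l$th cell has four sides, and its lateral vertices are endpoints. In type I, the top cell has only a left side and a right side. Define $\Re g$ by
\begin{equation}\label{eq:g}
\Re\phi_l=a-\operatorname{sgn}(\xi)\,Y+(2l-1)\pi\xi .
\end{equation}
This definition does not depend on $l$.

Inside the $l$th cell, $\Re\phi_l=a>0$. By the signs recorded after Lemma~\ref{lem:cells}, the sides of that cell are of two kinds.
\begin{itemize}
\item Just outside the lower right and upper left sides, $\Re\phi_l>0$. The same holds for the right side of the top cell in type I. Near these sides, $\Re\phi_l$ is the modulus of a harmonic function with nonzero gradient.
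\item Across the other sides, $\Re\phi_l$ is harmonic and becomes negative.
\end{itemize}

The sides of the first kind join to form the bands $I_0,\dots,I_k$. The band $I_0$ starts at the origin. For $1\le l<m$, the band $I_l$ crosses the eigenvalues transversally at $i\eta_l$, and near that point $\Re\phi=|F-2l\pi|\xi|-\pi\xi|$, with $F$ extended evenly. The band $I_k$ ends at $ib$. In type II it is the upper left side of the top cell, and does not meet $[0,i]$.

The function $\Re g$ is harmonic off the bands. Across $(0,i)$ this holds because $a$ and $\Re L$ have the same kink $-\pi|\xi|$. Above $i$ it follows by reflection. Moreover, $\Re g$ vanishes on the real axis and at infinity. It is thus the real part of a function $g=O(\lambda^{-1})$ with $g(\lambda^*)^*=-g(\lambda)$, analytic off the bands and links, whose jumps across the links are imaginary constants.

On each band, $\phi_++\phi_-$ is an imaginary constant. At each endpoint, $\phi'$ vanishes exactly like a square root, because the corresponding zero of $\Delta$ is simple.

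\subsection{Leaving the axis.}
On the bands and their conjugates we have $g'_++g'_-=2i(x+2t\lambda)+\ell$. Here $\ell$ is independent of $(x,t)$ and is analytic, apart from a logarithmic singularity at the origin. For nearby $(x,t)$ and nearby endpoints, put $\mathcal R^2=\prod(\lambda-\lambda_j)(\lambda-\lambda_j^*)$ and
\[
g'(\lambda)=\frac{\mathcal R(\lambda)}{2\pi i}\int_{\text{bands and conjugates}}\frac{2i(x+2ts)+\ell(s)}{\mathcal R_+(s)(s-\lambda)}\,ds .
\]
As in \cite[\S3.4]{LM}, impose the $2k+2$ real moment conditions expressing $g'=O(\lambda^{-2})$. Require also that $\Re\oint g'\,d\lambda=0$ around each of $I_1,\dots,I_k$, and that $\Re\phi=0$ at their endpoints. These are $4k+2$ real-analytic equations for the $2k+1$ complex endpoints.

A vector in the kernel of their Jacobian makes $\delta g'\,d\lambda$ a holomorphic differential with imaginary periods, so $\delta g'=0$. The coefficient of $(\lambda-\lambda_j)^{-1/2}$ in $\delta g'$ is a nonzero multiple of $\delta\lambda_j$. Hence the Jacobian is invertible, and $g$ continues uniquely and analytically to nearby $(x,t)$.

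The bands are regular level curves of $\Re\phi$ between simple endpoints, so they persist, together with the signs beside them. This includes $I_0$ near the origin. There the continuation of $\phi$ from either side is analytic, and $\Re\phi(0)=0$ by symmetry. The union of the neighborhoods so obtained is $\mathcal U_k$.

\subsection{Removal of poles, lenses and error analysis.}
We describe the contours at $x=0$. All the inequalities used are strict, away from the bands and endpoints, and so persist nearby.

For $1\le l\le m$, let $V_l$ be the $l$th cell enlarged by thin collars along its sides of the second kind. The outer edge of a collar starts at an endpoint and runs just outside the cell. Near $i\eta_l$ or $i\eta_{l-1}$, it crosses the wedge between two cells and stops at an interior point of the adjacent band. There are two exceptions. The lower left collar of the first cell widens and ends at $-\epsilon$ on the real axis. In type II, the upper right collar of the top cell ends at $ib$.

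Let $V_0$ be a small region bounded by $I_0$, by $[0,\epsilon]$, and by an arc from $\epsilon$ to $I_0$. By \eqref{eq:g}, $\Re\phi_l<0$ on all these outer edges of $V_l$, except at band endpoints. The regions $V_l$, with the points $i\eta_l$, cover the eigenvalues.

In $V_l$ set
\[
\mathbf M=\mathbf m\begin{bmatrix}1&0\\-f_l&1\end{bmatrix}.
\]
Put $\mathbf M=\mathbf m$ in the rest of the upper half-plane, and extend by symmetry. Then $\mathbf Me^{-g\sigma_3/\hbar}$ has no poles, and its jumps in the upper half-plane are lower triangular. On the outer edges they are exponentially close to $\mathbb I$ away from the endpoints. On a band, the off-diagonal entry is a unimodular constant times $\tau$. Here $\tau=T$ on the part that separates two regions $V_l$, and $\tau=S$ on the rest, which includes the endpoints. Thus $S$ and $T$ occur only where their estimates hold, except at the origin.

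These local configurations are the ones treated in \cite[\S\S3.3, 3.5--3.7]{LM}, and we take the same steps.
\begin{enumerate}
\item[(1)] Open lenses about the bands, using upper triangular factors with diagonal entries $\tau^{\pm1/2}$ and off-diagonal entry proportional to $\tau^{-1/2}e^{-\phi/\hbar}$. The band jumps become those of the outer model problem, and this defines the constants in $\Psi_N$. Since $\Re\phi>0$ beside the bands, the jumps on the lens boundaries are $\mathbb I+O(\hbar)$ away from the endpoints.

\item[(2)] Where $\tau$ changes from $T$ to $S$, a short arc crosses the lens; on one side it is an outer edge. The jump across it is $\mathbb I+O(\hbar)$, because $e^{-\phi/\hbar}$ is bounded in the lens.

\item[(3)] Extend the two lenses of $I_0$ to the real intervals $(0,\pm\epsilon)$, with $\tau=T$. By \cite[Proposition 1]{LM}, this removes the jumps on these intervals exactly, and the boundary values are continuous at the origin. By \eqref{eq:g}, $\Re\phi=\pi\epsilon>0$ at $\pm\epsilon$, so the lens boundaries can be taken to end there.

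\item[(4)] In a fixed disk about each endpoint, remove the factor $S$ by multiplying by $S^{\pm\sigma_3/2}$, and use the Airy parametrix. It satisfies the jump conditions exactly, and matches $\dot{\mathbf P}$ to $O(\hbar)$ on the boundary of the disk. The disk about $ib$ avoids the eigenvalues because $b>1$.
\end{enumerate}

The ratio of the transformed matrix to the parametrix tends to $\mathbb I$ at infinity. Its jumps are uniformly $\mathbb I+O(\hbar)$, on a compact contour independent of $\hbar$. By small-norm theory, its coefficient of $\lambda^{-1}$ is $O(\hbar)$. Therefore $\psi_N=2i\lim\lambda\dot P_{12}+O(\hbar)$, locally uniformly in $\mathcal U_k$. This proves part (ii), and completes the proof of Theorem~\ref{thm}.\qed

\section{Conclusion}
We have established the following for the $N$-soliton.
\begin{itemize}
\item The secondary caustic exists on the axis, as the second of infinitely many transitions. Each transition raises the genus by exactly two, and the genus never decreases.
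\item Each transition is a gradient catastrophe, and the $k$th occurs at time $\pi k/2+O(1)$.
\item The scenario proposed in \cite{LM} holds on the axis. At $t_k$, a critical point of $\phi_k=\phi_1-2i(k-1)\theta^0$ runs into the top endpoint. A new band is born on the boundary of the outermost region $V_k$. It crosses the eigenvalues before $t_{k+1}$, and this brings in the next interpolant.
\item The error estimate $O(N^{-1})$ holds in an open region of the $(x,t)$-plane for every positive even genus.
\end{itemize}
We have not traced the caustic curves away from the axis, where the symmetry used in \S\ref{sec:curve} is lost. Nor have we given asymptotics at the times $t_k$ or at the times in $E_k$. At $t_k$ the degeneration is the cubic one that leads to the Painlev\'e I equation at $t_1$ \cite{BT}. We expect a similar description for every $k$, but have not proved it.

\end{document}
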